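\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Var}{Var}

\title{Proper $3$-colorings of $\Z^2$ are finitarily Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ray and Spinka proved that the measure of maximal entropy for proper $3$-colorings of $\Z^2$ is isomorphic to an i.i.d.\ process. We prove that the isomorphism can be chosen finitary in both directions. We also construct a finitary coding of this measure whose coding radius has a tail bounded, up to logarithms, by the influence of the boundary on one vertex. Using the recently obtained Gaussian free field limit of square ice, we show that this tail is $r^{-1/6+o(1)}$ and that no finitary coding has a better exponent.
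\end{abstract}

\maketitle

\section{Introduction}

A \textbf{proper $3$-coloring} of $\Z^2$ is a map $X\colon\Z^2\to\{0,1,2\}$ taking different values at the two ends of every edge. Call a vertex even or odd according to the parity of its coordinate sum, and let $\Lambda_r=[-r,r]^2\cap\Z^2$. Color $\Lambda_r$ uniformly at random, subject to its boundary alternating between two fixed colors. Ray and Spinka~\cite{RS} showed that these measures converge to a translation-invariant measure $\mu$, and that $\mu$ is isomorphic to an i.i.d.\ process. As explained there, $\mu$ is the unique measure of maximal entropy for $3$-colorings, and its entropy is Lieb's constant $\frac32\log\frac43$~\cite{Lieb}.

Suppose that a finite-valued field $X$ is a translation-equivariant measurable function of a field $Y$. The \textbf{coding radius} $R$ is the least $r$ such that the values of $Y$ on $\Lambda_r$ determine $X_0$, up to null sets. The map is \textbf{finitary} if $R<\infty$ almost surely. A \textbf{finitary coding} is a finitary map from an i.i.d.\ process, and a \textbf{finitary isomorphism} is a finitary map with a finitary inverse. The isomorphism of~\cite{RS} comes from Ornstein theory and is only known to be measurable. Ray and Spinka asked whether $\mu$ has a finitary coding. We prove that their theorem itself holds in the finitary category.

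\begin{thm}\label{thm:main}
The measure $\mu$ is finitarily isomorphic to every finite-valued i.i.d.\ process on $\Z^2$ of entropy $\frac32\log\frac43$.
\end{thm}

For example, the i.i.d.\ process may consist of one biased coin at each vertex.

We next ask how local a coding of $\mu$ can be. Let $\nu_r^+$ be the law of a uniform coloring of $\Lambda_{r+2}$ in which all even vertices outside $\Lambda_r$ have color $0$. Define $\nu_r^-$ in the same way with odd vertices, and set
\[ \Delta(r):=\nu_r^+(X_0=0)-\nu_r^-(X_0=0). \]
This quantity lies between two negative powers of $r$; see~\eqref{eq:poly}.

\begin{thm}\label{thm:tail}
The measure $\mu$ has a finitary coding, equivariant under all isometries of $\Z^2$, with
\[ \P(R>r)\le C\Delta(r)\log^2r\qquad\text{for all }r\ge2. \]
Conversely, if some finitary coding of $\mu$ satisfies $\P(R>r)\le r^{-\beta+o(1)}$ with $0<\beta\le1$, then $\Delta(r)\le r^{-\beta+o(1)}$.
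\end{thm}

\begin{thm}\label{thm:exponent}
The coding of Theorem~\ref{thm:tail} satisfies $\P(R>r)=r^{-1/6+o(1)}$. Every finitary coding of $\mu$, from any i.i.d.\ process, satisfies $\P(R>r)\ge r^{-1/6-o(1)}$.
\end{thm}

Thus the coding radius can have all moments of order below $\frac16$, and none of order above $\frac16$.

Two remarks concern the scope of these results. First, Theorem~\ref{thm:exponent} relies on the Gaussian free field limit of square ice, which we quote as Theorem~\ref{thm:gff} from the recent preprints~\cite{OAI,ADHLM}. Theorems~\ref{thm:main} and~\ref{thm:tail} do not use it. Second, the coding of Theorem~\ref{thm:tail} uses continuous labels and is not invertible, and we prove no upper tail bound for the isomorphism of Theorem~\ref{thm:main}. We do not know whether an isomorphism can attain the exponent $\frac16$.

\medbreak
\noindent\textbf{Related results.}
Keane and Smorodinsky~\cite{KS,KS2} proved that entropy classifies finite-valued i.i.d.\ processes, and mixing finite-state Markov chains, up to finitary isomorphism. A finitary coding does not in general yield such an isomorphism, by an example of Gabor~\cite{Gabor}. So Theorem~\ref{thm:main} would not follow from a positive answer to the question in~\cite{RS}.

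Van den Berg and Steif~\cite{BS} constructed finitary codings for monotone Markov random fields in the uniqueness regime, and Harel and Spinka~\cite{HS} treated monotone models of infinite range. Finitary codings for certain gradients of the localized six-vertex height function were found in~\cite{RSgrad}. Holroyd, Schramm and Wilson~\cite{HSW} constructed a finitary $3$-coloring of $\Z^2$ with a power-law tail, without prescribing its law, and showed that every finitary $3$-coloring has $\E R^2=\infty$.

The number $\frac16$ is half of the exponent $\frac13$ predicted for staggered color correlations in~\cite{NNS}. Convergence of the six-vertex height function to the Gaussian free field was proved in~\cite{DKLM} for a range of weights not containing square ice, and was used in~\cite{Chen} to compute critical exponents of the four-state Potts model. Section~\ref{sec:exponent} is in the same spirit.

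\section{Stably Bernoulli fields}\label{sec:stable}

We first look for an isomorphism after adding independent noise of infinite entropy, and remove the noise afterwards. In this section all fields are translation-invariant, and take values in a finite set, a cube $[0,1]^k$, or a product of the two. We write $X\cong Y$ if there is a measure-preserving equivariant homeomorphism between invariant sets of full measure, in the product topologies. For finite-valued fields this means exactly that $X$ and $Y$ are finitarily isomorphic.

Let $V$ denote an i.i.d.\ field of uniform $[0,1]$ variables, independent of any field it is paired with. By interleaving binary digits, any finite tuple of independent copies of $V$ is $\cong V$. By cutting $[0,1]$ into intervals, $(Y,V)\cong V$ for every finite-valued i.i.d.\ process $Y$.

\begin{defn}
A finite-valued field $X$ is \textbf{stably Bernoulli} (in the finitary sense) if $(X,V)\cong V$.
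\end{defn}

Recall that $X$ is a Markov random field if its conditional law in any finite set, given the values outside, depends only on the values adjacent to that set.

\begin{thm}\label{thm:cancel}
Let $X$ be a finite-valued, stably Bernoulli Markov random field on $\Z^2$ with positive entropy. Then $X$ is finitarily isomorphic to every finite-valued i.i.d.\ process of the same entropy.
\end{thm}

The proof does not involve colorings, and we defer it to Section~\ref{sec:cancel}.

\section{Proof outline}\label{sec:outline}

The statement about colorings that we need is the following.

\begin{thm}\label{thm:stable}
The measure $\mu$ is stably Bernoulli.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The measure $\mu$ is a Markov random field of positive entropy, so Theorems~\ref{thm:stable} and~\ref{thm:cancel} apply.
\end{proof}

Throughout, $C$ and $c$ denote positive constants that may change between occurrences.

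\subsection{Loops and the height function}

For $\eta\subset\Z^2$, let $G(\eta)$ be the graph on $\eta$ in which vertices at distance $\sqrt2$ are joined by a segment. A \textbf{loop} is a simple cycle of $G(\Z^2)$. Its vertices have a common parity. We write $\Int\gamma$ for the set of vertices strictly inside a loop $\gamma$, and say that $\gamma$ \textbf{surrounds} $A$ if $A\subset\Int\gamma$. Let $\gamma_r^+$ and $\gamma_r^-$ be the innermost even and odd loops surrounding $\Lambda_r$.

A height function is an integer-valued function that changes by exactly $1$ along each edge of $\Z^2$. A \textbf{level loop} is a loop on which it is constant. Let $\phi_\gamma$ be the uniform measure on height functions $h$ on $\gamma\cup\Int\gamma$ that vanish on $\gamma$. Then $h+j$ modulo $3$ is a uniform coloring given that $\gamma$ has color $j$. For $j=0$ we denote its law by $\nu_\gamma$. On $\Lambda_r$, the measures $\nu_r^\pm$ and $\nu_{\gamma_r^\pm}$ coincide.

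Given a coloring, let $I$ be the set of vertices of color $0$. An \textbf{$I$-loop} is a loop contained in $I$. The components of $\Z^2\setminus I$ are the \textbf{Kempe chains}. Each chain can be colored by $1$ and $2$ in exactly two ways.

\subsection{Preliminary results}

We use the following results of Ray and Spinka, which rest on the crossing estimates of~\cite{DHLRR}. As in~\cite{RS}, the region enclosed by a loop counts as a domain.

\begin{thm}[{\cite[Theorem 3.1, Corollary 4.2, Proposition 4.1]{RS}}]\label{thm:RS}\
\begin{enumerate}[(a)]
\item The limit $\mu$ does not depend on the two boundary colors, and is invariant under permutations of the colors. Given the colors outside a finite set, the colors inside are uniform among the proper extensions.
\item Let $k\ge1$ and $K\ge2$. Sample a coloring from $\mu$, or uniformly inside a monochromatic loop surrounding $\Lambda_{Kk}$. With probability at least $1-CK^{-c}$, the box $\Lambda_{Kk}$ contains both an even and an odd $I$-loop surrounding $\Lambda_k$.
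\item Let $\gamma$ be an even loop surrounding $0$, and let $h\sim\phi_\gamma$. The essential loops are $\gamma$ and, recursively, the outermost level loop surrounding $0$ inside the previous one whose height differs from it by $2$. For $k\ge200$, $a\ge1$ and $n\ge Ca$, the probability that at least $n$ essential loops meet $\Lambda_{2^ak}\setminus\Lambda_k$ is at most $\exp(-cn\log\min\{n/a,k\})$.
\end{enumerate}
\end{thm}

Part (b) is stated in~\cite{RS} for even loops in finite volume. The odd case follows by a unit translation, and the case of $\mu$ by taking a limit.

The next result is needed only for Theorem~\ref{thm:exponent}. The preprint~\cite{OAI} proves that the full-plane height function of square ice converges to the Gaussian free field with covariance $-\frac6\pi\cdot\frac1{2\pi}\log|x-y|$. By~\cite[Theorem 1.4]{ADHLM}, full-plane convergence implies convergence to the Dirichlet field, with the same constant, in simply connected domains with zero boundary values. We use one special case.

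\begin{thm}[\cite{OAI,ADHLM}]\label{thm:gff}
Fix an integer $K\ge2$ and let $h\sim\phi_{\gamma^\pm_{Kr}}$. As $r\to\infty$, the average of $h$ over $\Lambda_r$ converges in law to a centered Gaussian. Its variance is $\frac6\pi$ times the average over $x,y\in[-1,1]^2$ of the Dirichlet Green function of $(-K,K)^2$, and so equals $\frac3{\pi^2}\log K+O(1)$.
\end{thm}

\subsection{Proof strategy}

Some boundary colorings freeze an entire box, so we cannot couple all boundary conditions directly. We therefore keep only the set $I$. By planarity, its law is monotone once the order is reversed on odd vertices. Similar monotonicity is known for the height modulo $4$~\cite{GP,Lis}. We sample $I$ one vertex at a time and squeeze it between two extreme samples, as in~\cite{BS,HJL,HS}. Keeping the unused part of each random label makes this procedure invertible, which gives Theorem~\ref{thm:stable}.

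Given $I$, each Kempe chain needs one fair coin, as in the Wang--Swendsen--Koteck\'y algorithm~\cite{WSK}. The difficulty in Theorem~\ref{thm:tail} is that a chain is not a monotone function of $I$. We attach its coin instead to a face of the graph formed by one parity class of $I$, which is monotone. The error is then controlled by the parity of the innermost $I$-loop around the origin.

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:proof}

\subsection{Monotonicity of a color class}

If $\eta$ is an independent set of $\Z^2$, then $G(\eta)$ is a plane graph. For finite $\eta$, let $\cyc(\eta)$ be the dimension of its cycle space.

\begin{lemma}\label{lem:faces}
If $\eta$ is independent, then each face of $G(\eta)$ contains exactly one component of $\Z^2\setminus\eta$. In particular, for finite $\eta$ there are $\cyc(\eta)$ finite components.
\end{lemma}

\begin{proof}
An edge of $\Z^2$ with no endpoint in $\eta$ does not meet $G(\eta)$, so each component lies in one face. Removing $G(\eta)$ from a closed unit square leaves one or two pieces. The corners lying in a given piece form a nonempty connected subset of $\Z^2\setminus\eta$, and two pieces that meet share such a corner. Hence the vertices in each face form a nonempty connected set. The last claim is Euler's formula.
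\end{proof}

Encode $I$ by spins: set $s_v=+1$ if $v$ is even and in $I$, or odd and not in $I$, and $s_v=-1$ otherwise. Increasing $s$ adds even vertices to $I$ and removes odd ones. Let $\Lambda_*$ be a large box. Let $\P_*$ be the law of $s$ for a uniform coloring in which, outside $\Lambda_*$, even vertices have color $1$ and odd vertices have color $2$. By Theorem~\ref{thm:RS}(a), $\P_*$ converges to the law of $s$ under $\mu$ as $\Lambda_*$ grows.

\begin{lemma}\label{lem:mono}
For every $A\subset\Lambda_*$, the measure $\P_*(\,\cdot\mid s|_A=\xi)$ is stochastically increasing in $\xi$, among those $\xi$ of positive probability.
\end{lemma}

\begin{proof}
The set $I$ is independent if and only if $s_u\le s_v$ whenever $u$ is even and $v$ is a neighbor of $u$. This condition is preserved by pointwise maxima and minima. By Lemma~\ref{lem:faces}, an independent set $I\subset\Lambda_*$ has weight
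\[ w(s)=2^{\cyc(I_{\rm even})+\cyc(I_{\rm odd})}. \]
The cycle spaces of $G(\eta)$ and $G(\eta')$ intersect in that of $G(\eta\cap\eta')$, and both lie in that of $G(\eta\cup\eta')$. So $\cyc$ is supermodular, and $w(s\vee s')w(s\wedge s')\ge w(s)w(s')$. The lemma follows from Holley's inequality, in the form given by the four functions theorem~\cite{AD}, which allows zero weights.
\end{proof}

By a \textbf{boundary condition} for a box $\Lambda$ we mean a conditioning of some $\P_*$ on all spins outside $\Lambda$, where $\Lambda_*$ contains the $2$-neighborhood of $\Lambda$. Setting all spins of $\Lambda_*\setminus\Lambda$ to $+1$, or all to $-1$, gives laws $\nu^\pm_\Lambda$ on $\Lambda$ that do not depend on $\Lambda_*$. For $\Lambda=\Lambda_r$ these are the laws of $s$ under $\nu_r^\pm$. We extend their samples by $\pm1$ outside $\Lambda$. Every boundary condition gives a law between $\nu_\Lambda^-$ and $\nu_\Lambda^+$, and hence so does $\mu$. In particular $\Delta$ is non-increasing.

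Given $\gamma\subset I$, the coloring inside a loop $\gamma$ has law $\nu_\gamma$ and is independent of the outside. So for an even loop $\gamma\subset\Lambda$, the measure $\nu_\gamma$ dominates $\nu^+_\Lambda$ on $\Int\gamma$. For an odd loop, it is dominated by $\nu^-_\Lambda$.

\subsection{Level loops}

We first record a deterministic fact.

\begin{lemma}\label{lem:separate}
Let $\gamma$ be a level loop of height $0$, and let $A\subset\Int\gamma$ be a single vertex or a level loop, of height at least $2$. Then some level loop of height $1$ in $\Int\gamma$ surrounds $A$.
\end{lemma}

\begin{proof}
Let $\bar A$ be $A$ together with its interior, a connected set. Let $\eta$ be the set of vertices of height $1$ in $\Int\gamma\setminus\bar A$. Every path from $\bar A$ to $\gamma$ meets $\eta$. By Lemma~\ref{lem:faces}, $\bar A$ lies in a bounded face of $G(\eta)$. Take the outer cycle of this face.
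\end{proof}

Let $\gamma$ surround $0$ and let $h\sim\phi_\gamma$. Put $L_0=\gamma$. Given a loop $L_i$, let $L_{i+1}$ be the outermost level loop of the opposite parity that lies in $\Int L_i$ and surrounds $0$. If there is none and $L_i$ is even, stop. If there is none and $L_i$ is odd, set $L_{i+1}=\{0\}$ and stop. This gives disjoint sets $L_0,\dots,L_N$, with $L_N$ even. Let $H_i$ be the height of $L_i$. This sequence, and the identity~\eqref{eq:m} below, appear in the proof of~\cite[Corollary 4.6]{RS}, where the argument is credited to Peled.

\begin{lemma}\label{lem:walk}\
\begin{enumerate}[(a)]
\item Given the sequence $(L_i)$, the heights $(H_i)$ form a simple random walk, and $H_N=h(0)$.
\item Suppose that a level loop $\beta\subset\Int L_j$ surrounds $0$ and has height $k\ne H_j$. Then for some $i>j$ we have $H_i=k$ and $\Int\beta\subset\Int L_i$.
\item For each $\lambda>0$ there is $C_\lambda$ such that, for all $\gamma$, $k\ge C_\lambda$, $a\ge1$ and $n\ge C_\lambda a$,
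\[ \phi_\gamma(\text{at least $n$ of the $L_i$ meet }\Lambda_{2^ak}\setminus\Lambda_k)\le e^{-\lambda n}. \]
\item If $\gamma$ does not surround $\Lambda_r$ and $1\le k\le r$, then the expected number of $i$ with $L_i\not\subset\Lambda_k$ is at most $C\log(2r/k)$. Also $\phi_\gamma[N]\le C\log(2r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{lem:separate} gives $|H_{i+1}-H_i|=1$ and $|h(0)-H_N|\le1$, so $h(0)=H_N$ by parity. The loops $L_0,\dots,L_i$ are found without looking inside $L_i$. Hence reflecting $h$ about $H_i$ inside $L_i$ preserves the measure and the whole sequence of loops, and negates all steps after time $i$. These reflections generate all sign changes of the steps.

(b) If $|k-H_j|\ge2$, then $\beta\subset\Int L_{j+1}$ by Lemma~\ref{lem:separate}, and $H_{j+1}\ne k$. If $|k-H_j|=1$, then $\Int\beta\subset\Int L_{j+1}$. In that case either $H_{j+1}=k$, or the two loops are disjoint and $\beta\subset\Int L_{j+1}$. Now iterate.

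(c) We may assume that $\gamma$ is even, by passing to $L_1$. By (b), a loop $L_{2i}$ is essential whenever $H_{2i}\ne H_{2i-2}$. Given the loops, these events are independent and have probability $\frac12$. The indices of the loops meeting the annulus are consecutive. So if at least $n\ge20$ loops meet it, then with conditional probability at least $\frac12$, at least $n/5$ essential loops do. Apply Theorem~\ref{thm:RS}(c).

(d) Every $L_i$ meets $\Lambda_r$, so those not contained in $\Lambda_k$ meet $\Lambda_{2r}\setminus\Lambda_k$. Apply (c) with $\lambda=1$. Small scales contribute a constant, since only boundedly many of the disjoint sets $L_i$ meet a box of bounded size.
\end{proof}

Define $m_\gamma:=\phi_\gamma[2^{-N}]$ and $m^\pm(r):=m_{\gamma^\pm_r}$. Let $S_v:=\pm(\1_{v\in I}-\frac13)$, with the plus sign for even $v$. This is an increasing function of $s_v$. A simple random walk from $0$ lies in $3\Z$ at time $i$ with probability $\frac13+\frac23(-\frac12)^i$. Since $N$ has the parity of $\gamma$,
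\begin{equation}\label{eq:m}
\nu_\gamma[S_0]=\pm\tfrac23m_\gamma,\qquad\text{and so}\qquad\Delta(r)=\tfrac23\big(m^+(r)+m^-(r)\big),
\end{equation}
with the plus sign for even $\gamma$. Monotonicity then gives
\begin{equation}\label{eq:domain}
m_\gamma\ge m^+(r)\ \text{ for even }\gamma\subset\Lambda_r,\qquad m_\gamma\ge m^-(r)\ \text{ for odd }\gamma\subset\Lambda_r.
\end{equation}
Next, condition $\P_*$ on $I\subset\Int\gamma$. The loop $\gamma$ then has constant color $1$ or $2$. A walk started outside $3\Z$ avoids $3\Z$ for $N$ steps with probability $2^{-N}$, so Lemma~\ref{lem:walk}(a,b) gives
\begin{equation}\label{eq:arm}
m_\gamma=\P_*\big(0\notin I\text{ and no $I$-loop surrounds }0\ \big|\ I\subset\Int\gamma\big).
\end{equation}
Using Theorem~\ref{thm:RS}(b) for the upper bound, and Jensen's inequality with Lemma~\ref{lem:walk}(d) for the lower bound, we get
\begin{equation}\label{eq:poly}
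cr^{-C}\le\Delta(r)\le Cr^{-c}\qquad(r\ge1).
\end{equation}

\subsection{An invertible sampling procedure}\label{sec:sample}

Let $T$ and $U$ be independent copies of $V$. For a box $\Lambda$ and a sign $\pm$, visit the vertices of $\Lambda$ in increasing order of $T$. On reaching $v$, let $p_v^{\Lambda,\pm}$ be the conditional $\nu^\pm_\Lambda$-probability that $v\in I$, given the spins already assigned. Put $v$ in $I$ if and only if $U_v\le p_v^{\Lambda,\pm}$. Given $T$, the result $s^{\Lambda,\pm}$ has law $\nu_\Lambda^\pm$.

Let $\Lambda\subset\Lambda'$. We claim that
\begin{equation}\label{eq:sandwich}
s^{\Lambda,-}\le s^{\Lambda',\pm}\le s^{\Lambda,+},
\end{equation}
and that $p_v^{\Lambda',\pm}$ lies between $p_v^{\Lambda,-}$ and $p_v^{\Lambda,+}$ for $v\in\Lambda$. Indeed, $p_v^{\Lambda',\pm}$ is an average, over boundary conditions for $\Lambda$, of conditional probabilities given the earlier spins of $s^{\Lambda',\pm}$ in $\Lambda$. Both claims therefore follow from Lemma~\ref{lem:mono}, by induction along the order.

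For $\Lambda=v+\Lambda_r$ we have
\[ \P(s_v^{\Lambda,+}\ne s_v^{\Lambda,-})=\E|p_v^{\Lambda,+}-p_v^{\Lambda,-}|=\Delta(r)\to0. \]
So, almost surely as $\Lambda\uparrow\Z^2$, the fields $s^{\Lambda,\pm}$ converge to a common limit $s$, and the thresholds converge to a common limit $p_v$. The set $I$ encoded by $s$ is independent of $T$ and has the law of the color class under $\mu$. It is a finitary function of $(T,U)$ by~\eqref{eq:sandwich}. It is equivariant under all isometries, since those that change parity merely exchange the two signs.

By Theorem~\ref{thm:RS}(b), all Kempe chains are finite. By Theorem~\ref{thm:RS}(a), the conditional law of the coloring given $I$ is invariant under exchanging $1$ and $2$ on any one chain. Hence coloring the chains by independent fair coins produces a sample of $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We first show that $p_v$ can be recovered from $(T,s)$. For a box $\Lambda\ni v$, let $J_\Lambda$ be the smallest closed interval containing the conditional probabilities that $v\in I$, given the values of $s$ on $\{u\in\Lambda:T_u<T_v\}$, under all compatible boundary conditions for $\Lambda$. This interval depends only on $s|_\Lambda$ and the ordering of $T|_\Lambda$. For large $\Lambda'$ we have $s^{\Lambda',+}=s$ on $\Lambda$, so $p_v^{\Lambda',+}\in J_\Lambda$. Thus $p_v\in J_\Lambda$. On the other hand, $J_\Lambda$ lies between $p_v^{\Lambda,-}$ and $p_v^{\Lambda,+}$, by~\eqref{eq:sandwich} and Lemma~\ref{lem:mono}. Hence $J_\Lambda$ shrinks to $p_v$. On a set of full measure, $p_v$ is therefore a continuous function of $(T,s)$, as well as of $(T,U)$.

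Define
\[ U'_v:=\frac{U_v}{p_v}\quad\text{if }v\in I,\qquad U'_v:=\frac{U_v-p_v}{1-p_v}\quad\text{if }v\notin I. \]
The same formulas with $s^{\Lambda,+}$ and $p^{\Lambda,+}$ give variables that are i.i.d.\ uniform and independent of $(T,s^{\Lambda,+})$. Passing to the almost sure limit, $U'$ is i.i.d.\ uniform and independent of $(T,s)$.

Let $W$ be a third copy of $V$. For each Kempe chain, use the first binary digit of $W$ at its lexicographically first vertex to give that vertex color $1$ or $2$, and delete the digit. This produces a coloring $X\sim\mu$ and a field $W'$ such that $X,T,U',W'$ are independent and the last three are copies of $V$. The map $(T,U,W)\mapsto(X,T,U',W')$ is translation-equivariant and continuous on a set of full measure. So is its inverse, which reads $s$ and the deleted digits from $X$, then $p$ from $(T,s)$, and then $U$ from $(s,p,U')$. Hence $V\cong(X,V)$.
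\end{proof}

\section{Proofs of Theorems~\ref{thm:tail} and~\ref{thm:exponent}}

\subsection{The innermost loop}

Set $\Gamma=\{0\}$ if $0\in I$. Otherwise let $\Gamma$ be the innermost $I$-loop surrounding $0$, which exists almost surely under $\mu$ and under $\nu_r^\pm$. Let $\mathcal E$ be the event that $\Gamma$ is even. Increasing $s$ destroys no even $I$-loop and creates no odd one, so $\mathcal E$ is increasing. Put
\[ \delta(r):=\nu_r^+(\mathcal E)-\nu_r^-(\mathcal E). \]

\begin{lemma}\label{lem:delta}
For $r\ge2$ we have $\delta(r)\le C\Delta(r)\log r$. For $r\ge0$ and any boundary condition for $\Lambda_r$, the probability that $0\notin I$ and no $I$-loop in $\Lambda_r$ surrounds $0$ is at most $\delta(r)$.
\end{lemma}

\begin{proof}
Realize $\nu_r^\pm$ as $h$ modulo $3$, and let $j\le N$ be the last time with $H_j\in3\Z$. By Lemma~\ref{lem:walk}(a,b), $\Gamma$ has height $H_j$. So $\mathcal E$ occurs if and only if $N-j$ is even. A walk started in $3\Z$ avoids $3\Z$ in the next $k$ steps with probability $q_k$, where $q_0=1$ and $q_k=2^{1-k}$ for $k\ge1$. Thus
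\[ \nu_r^\pm(\mathcal E\mid N)=\sum_{\substack{0\le k\le N\\k\text{ even}}}q_k\Big(\tfrac13+\tfrac23\big(-\tfrac12\big)^{N-k}\Big)=\tfrac59+O\big((N+1)2^{-N}\big). \]
The constant $\frac59$ cancels in $\delta(r)$. Since $(N+1)2^{-N}\le(n+1)(2^{-N}+2^{-n})$ for every $n\ge0$, we obtain $\delta(r)\le C(n+1)(\Delta(r)+2^{-n})$. Take $n=\lceil C\log r\rceil$ and use~\eqref{eq:poly}.

For the second claim, let $\mathcal B_e$ (respectively $\mathcal B_o$) be the event that $\Gamma$ exists, lies in $\Lambda_r$, and is even (respectively odd). Both depend only on $s|_{\Lambda_r}$. The first is increasing and the second is decreasing. The probability that neither occurs is therefore at most
\[ 1-\nu_r^-(\mathcal B_e)-\nu_r^+(\mathcal B_o)=1-\nu_r^-(\mathcal E)-\nu_r^+(\mathcal E^c)=\delta(r).\qedhere \]
\end{proof}

\subsection{The coding}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:tail}]
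Construct $I$ from $(T,U)$ as in Section~\ref{sec:sample}. Consider a Kempe chain $\mathcal K$. If the innermost $I$-loop around it is even, let $F(\mathcal K)$ be the set of odd vertices in the face of $G(I_{\rm even})$ containing $\mathcal K$. If that loop is odd, exchange the two parities in this definition.

The sets $F(\mathcal K)$ are finite and nonempty, and they are disjoint for distinct chains. Indeed, if two of them meet, then they come from the same face of the same graph. The outer cycle of this face is the innermost $I$-loop around both chains. So no $I$-loop separates the chains, and they coincide by Lemma~\ref{lem:faces}.

Give every vertex $w$ a further uniform label $T'_w$ and a fair coin $\omega_w\in\{1,2\}$. For each chain $\mathcal K$, let $w$ minimize $T'$ on $F(\mathcal K)$. Give color $\omega_w$ to the vertices of $\mathcal K$ with the parity of $w$, and color $3-\omega_w$ to the others. Distinct chains use distinct coins, so this is an isometry-equivariant coding of $\mu$.

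Fix $r\ge2$ and write $s^\pm=s^{\Lambda_r,\pm}$, so that $s^-\le s\le s^+$. For any of these three configurations, let $F$ be the set attached to the chain of $0$, with $F=\{0\}$ if $0\in I$. Write $F^\pm=F(s^\pm)$. Outside an event of probability at most $\Delta(r)+\delta(r)$, the configurations $s^+$ and $s^-$ agree at $0$ and agree on whether $\mathcal E$ occurs. Suppose that this is the case.

If $0\in I$, then $X_0$ is determined by the labels in $\Lambda_r$. Otherwise,
\[ F^+\subset F(s)\subset F^-\subset\Lambda_r\ \text{ on }\mathcal E,\qquad F^-\subset F(s)\subset F^+\subset\Lambda_r\ \text{ on }\mathcal E^c. \]
So $X_0$ is determined by the labels in $\Lambda_r$ unless $T'$ has different minimizers on $F^+$ and $F^-$. Given $(T,U)$, this has probability at most $\big|\log|F^+|-\log|F^-|\big|$, because $1-x\le-\log x$.

Let $f:=\log(|\Lambda_{r+2}|/|F|)$, so that $0\le f\le C\log r$ under $\nu_r^\pm$. In passing from $s^-$ to $s^+$, the function $f\1_{\mathcal E}$ never decreases and $f\1_{\mathcal E^c}$ never increases. Therefore
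\begin{equation}\label{eq:Rbound}
\P(R>r)\le\Delta(r)+\delta(r)+(\nu_r^+-\nu_r^-)[f\1_{\mathcal E}]+(\nu_r^--\nu_r^+)[f\1_{\mathcal E^c}].
\end{equation}
For an even loop $\gamma\subset\Lambda_r$ we have $\nu_r^\pm[f\1_{\Gamma=\gamma}]=\nu_r^\pm(\gamma\subset I)\,\nu_\gamma[f\1_{\Gamma=\gamma}]$, and likewise with $1$ in place of $f$. Since $\nu_r^+(\gamma\subset I)\ge\nu_r^-(\gamma\subset I)$, it follows that
\[ (\nu_r^+-\nu_r^-)[f\1_{\Gamma=\gamma}]\le C\log r\cdot(\nu_r^+-\nu_r^-)(\Gamma=\gamma). \]
This also holds for $\gamma=\{0\}$, where $f$ is constant, and for even $\gamma\not\subset\Lambda_r$, where $\nu_r^-(\Gamma=\gamma)=0$. Summing over $\gamma$ bounds the third term of~\eqref{eq:Rbound} by $C\delta(r)\log r$. The fourth is bounded in the same way using odd loops. Lemma~\ref{lem:delta} completes the proof.
\end{proof}

\subsection{A bound for arbitrary codings}

Let $\alpha:=\liminf_{r\to\infty}\log(1/\Delta(r))/\log r$.

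\begin{prop}\label{prop:lower}
Suppose that $\alpha<1$. For every finitary coding of $\mu$ and every odd $\ell\ge1$,
\[ c\,\Delta(C\ell r)\le\P(R>r)+\ell^{-1}r^{-\alpha+o(1)}\qquad\text{as }r\to\infty, \]
where $o(1)$ does not depend on $\ell$.
\end{prop}

\begin{proof}
Write $\bar S_B$ for the average of $S$ over a box $B$. It has mean zero under $\mu$. By color symmetry,
\[ \E\big[(\1_{X_u=1}-\1_{X_u=2})(\1_{X_v=1}-\1_{X_v=2})\big]=\mu(X_u=X_v)-\tfrac13=3\operatorname{Cov}(\1_{u\in I},\1_{v\in I}). \]
Conditioning the left side on $I$ shows that $3\E[S_uS_v]$ is the probability that $u$ and $v$ lie in the same Kempe chain. If $u+\Lambda_k$ and $v+\Lambda_k$ are disjoint, this is at most $\delta(k)^2$, by Lemma~\ref{lem:delta} applied in each box in turn. Since $\delta(k)\le k^{-\alpha+o(1)}$ and $\alpha<1$, summation gives
\[ \Var(\bar S_{\Lambda_r})\le r^{-2\alpha+o(1)}. \]

Define $n$ by $2n+1=\ell(2r+1)$, and tile $\Lambda_n$ by $\ell^2$ translates $B$ of $\Lambda_r$. Let $Z_B$ be the conditional expectation of $\bar S_B$ given the i.i.d.\ labels in $B+\Lambda_r$. Then $\E|\bar S_B-Z_B|\le\P(R>r)$ and $\Var(Z_B)\le\Var(\bar S_B)$. Each $Z_B$ is independent of all but boundedly many of the others. Hence
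\[ \E|\bar S_{\Lambda_n}|\le\P(R>r)+\ell^{-1}r^{-\alpha+o(1)}. \]

In the other direction, by Theorem~\ref{thm:RS}(b) there is a constant $K$ such that, with probability at least $\frac12$, some even $I$-loop in $\Lambda_{Kn}$ surrounds $\Lambda_n$. Condition on the outermost one. By~\eqref{eq:m} and~\eqref{eq:domain}, translated to $v\in\Lambda_n$, the conditional mean of $S_v$ is at least $\frac23m^+((K+1)n)$ for even $v$, and at least $\frac23m^-((K+1)n)$ for odd $v$. So $\E|\bar S_{\Lambda_n}|\ge c\Delta((K+1)n)$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:tail}]
Suppose that $\alpha<\beta\le1$. Apply Proposition~\ref{prop:lower} with $\ell\sim r^\ve$. Since $\Delta$ is non-increasing, we get $\alpha\ge\min\{\beta,\alpha+\ve\}/(1+\ve)$. For small $\ve>0$ the right side exceeds $\alpha$, a contradiction.
\end{proof}

\subsection{The exponent}\label{sec:exponent}

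Let $\bar h_r$ be the average of $h$ over $\Lambda_r$. If $\gamma$ surrounds $\Lambda_r$, let $N_r$ be the last index $i$ for which $L_i$ surrounds $\Lambda_r$.

\begin{lemma}\label{lem:cos}
If $\gamma$ surrounds $\Lambda_r$, then $c\,\phi_\gamma[2^{-N_r}]\le\phi_\gamma[\cos(\frac\pi3\bar h_r)]\le\phi_\gamma[2^{-N_r}]$.
\end{lemma}

\begin{proof}
For any loop $\beta$, extend $h\sim\phi_\beta$ by zero, and put $\Phi_\beta=\phi_\beta[\cos(\frac\pi3\bar h_r)]$ and $\sigma^2_\beta=\phi_\beta[\bar h_r^2]$. The \emph{children} of $\beta$ are all the outermost level loops $\beta_j\subset\Int\beta$ of the opposite parity. Their interiors are disjoint. Let $\psi$ be obtained from $h$ by replacing its values inside each child by the height of that child. Lemma~\ref{lem:separate} gives $|\psi|\le1$. Given $\psi$ and the children, the restrictions of $h-\psi$ to their interiors are independent, with the symmetric laws $\phi_{\beta_j}$. Hence
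\begin{equation}\label{eq:rec}
\Phi_\beta=\phi_\beta\Big[\cos\big(\tfrac\pi3\bar\psi_r\big)\prod_j\Phi_{\beta_j}\Big],\qquad\sigma_\beta^2=\phi_\beta\Big[\bar\psi_r^2+\sum_j\sigma^2_{\beta_j}\Big].
\end{equation}
We have $\cos(\frac\pi3x)\ge2^{-x^2}$ for $|x|\le1$. By induction on $|\Int\beta|$ and Jensen's inequality, $\Phi_\beta\ge2^{-\sigma_\beta^2}$.

Iterate the first identity in~\eqref{eq:rec} along $L_0,L_1,\dots$. As long as some child surrounds $\Lambda_r$, the cosine equals $\frac12$ and the other children contribute $1$. Thus $\Phi_\gamma=\phi_\gamma[2^{-N_r}\Pi]$, where
\[ \tfrac12\cdot2^{-\sum_j\sigma^2_{\beta_j}}\le\Pi\le1 \]
and the $\beta_j$ are now the children of $L_{N_r}$. None of them surrounds $\Lambda_r$.

It remains to bound $\sum_j\sigma^2_{\beta_j}$. Let $x,y\in\Lambda_r\cap\Int\beta_j$. By the same decomposition, $\phi_{\beta_j}[h(x)h(y)]$ is at most the expected number of loops in the sequence around $x$ that also surround $y$. Since $\beta_j$ does not surround $x+\Lambda_{2r}$, Lemma~\ref{lem:walk}(d) bounds this by $C\log(4r/\max\{1,\|x-y\|_\infty\})$. Each pair $x,y$ lies inside at most one $\beta_j$. Averaging over $x,y\in\Lambda_r$ gives $\sum_j\sigma^2_{\beta_j}\le C$.
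\end{proof}

Since $\frac12(\frac\pi3)^2\frac3{\pi^2}=\frac16$, Theorem~\ref{thm:gff} and Lemma~\ref{lem:cos} give
\begin{equation}\label{eq:scale}
cK^{-1/6}\le\phi_{\gamma^\pm_{Kr}}[2^{-N_r}]\le CK^{-1/6}\qquad\text{for }K\ge2\text{ and }r\ge r_0(K),
\end{equation}
with $c$ and $C$ independent of $K$. To multiply such bounds across scales, we need a comparison of boundary conditions.

\begin{lemma}\label{lem:mix}
There is a constant $K_0$ such that, for all $k\ge1$, every event $\mathcal A$ determined by $s|_{\Lambda_k}$ has probability at most $2\nu^+_{K_0k}(\mathcal A)$ under every boundary condition for $\Lambda_{K_0k}$.
\end{lemma}

\begin{proof}
Take $K_0=K_1^2$ with $K_1$ a large power of $2$. Let $\mathcal C$ be the increasing event that some even $I$-loop in $\Lambda_{K_0k}$ surrounds $\Lambda_{K_1k}$. By Theorem~\ref{thm:RS}(b), with $\nu^-_{K_0k}$-probability at least $\frac12$, the event $\mathcal C$ occurs and some odd $I$-loop in $\Lambda_{K_1k}$ surrounds $\Lambda_k$. So for some value $\beta$ of the innermost such odd loop, $\mathcal C$ has conditional probability at least $\frac12$. Outside $\beta$, this conditioning has the same effect as setting $s=-1$ on $\beta\cup\Int\beta$. By Lemma~\ref{lem:mono}, $\mathcal C$ has probability at least $\frac12$ given $s=-1$ on $\Lambda_k$ alone. The same then holds given any spins on $\Lambda_k$, under any boundary condition for $\Lambda_{K_0k}$.

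Let $\nu$ be the law under such a boundary condition. Decomposing according to the innermost even $I$-loop $\gamma\subset\Lambda_{K_0k}$ surrounding $\Lambda_k$,
\[ \nu(\mathcal A)\le2\nu(\mathcal A\cap\mathcal C)\le2\sum_\gamma\nu(\gamma\subset I)\,\nu_\gamma(\mathcal A,\ \gamma\text{ is innermost}). \]
Replacing $\nu(\gamma\subset I)$ by the larger $\nu^+_{K_0k}(\gamma\subset I)$ makes the sum at most $\nu^+_{K_0k}(\mathcal A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
It suffices to show that $\Delta(r)=r^{-1/6+o(1)}$. The upper bound for our coding then follows from Theorem~\ref{thm:tail}. For an arbitrary coding, Proposition~\ref{prop:lower} with $\ell\sim r^\ve$ gives $\P(R>r)\ge r^{-(1+\ve)/6-o(1)}$ for every $\ve>0$.

\smallskip\noindent\textbf{Lower bound.}
Let $m(r)=\min\{m^+(r),m^-(r)\}$. Suppose that $\beta$ surrounds $0$ but not $\Lambda_r$, and let $\tau$ be the number of terms of its sequence $(L_i)$ that are not contained in $\Lambda_r$. Either $L_\tau$ exists and is a loop in $\Lambda_r$, or $N\le\tau$. Conditioning on the exploration up to $L_\tau$ and using~\eqref{eq:domain}, we get
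\[ m_\beta\ge\phi_\beta[2^{-\tau}]\,m(r)\ge c\,m(r), \]
where the last step uses Lemma~\ref{lem:walk}(d) and Jensen's inequality. Now work under $\phi_{\gamma^\pm_{Kr}}$. Apply this bound to $\beta=L_{N_r+1}$ when that is a loop; otherwise $N\le N_r+1$. By~\eqref{eq:scale},
\[ m(Kr)\ge cK^{-1/6}m(r)\qquad\text{for }r\ge r_0(K). \]
Iterating and then letting $K\to\infty$ gives $m(r)\ge r^{-1/6-o(1)}$.

\smallskip\noindent\textbf{Upper bound.}
Fix $\ve>0$. Let $\mathcal A_r$ be the event that no $I$-loop in $\Lambda_{Kr}$ surrounds $\Lambda_r$. It depends only on the spins in $\Lambda_{Kr}\setminus\Lambda_r$. Under $\nu^+_{K_0Kr}$, let $J$ be the number of $L_i$ not contained in $\Lambda_{Kr}$. On $\mathcal A_r$, the heights $H_J,\dots,H_{N_r}$ avoid $3\Z$. Given the loops, this has probability at most $2^{J-N_r}$.

By Lemma~\ref{lem:walk}(c) with $\lambda=1/\ve$ and $2^a=2K_0$, the probability that $J\ge\ve\log K$ is at most $1/K$ once $K$ is large. Together with~\eqref{eq:scale}, this gives
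\[ \nu^+_{K_0Kr}(\mathcal A_r)\le CK^{\ve-1/6}\qquad\text{for large $K$ and }r\ge r_0(K_0K). \]
By Lemma~\ref{lem:mix}, the same bound holds under every boundary condition for $\Lambda_{K_0Kr}$, after doubling $C$.

Put $r_j=(K_0K)^jr_0(K_0K)$ for $j\ge1$. The event in~\eqref{eq:arm} for $\gamma=\gamma_n^\pm$ implies $\mathcal A_{r_j}$ for all $j$ with $r_{j+1}\le n$. Conditioning successively from the outside inwards,
\[ m^\pm(n)\le C_K\big(CK^{\ve-1/6}\big)^{\log n/\log(K_0K)}. \]
Letting $K\to\infty$ and then $\ve\to0$ gives $m^\pm(n)\le n^{-1/6+o(1)}$. Both bounds transfer to $\Delta$ by~\eqref{eq:m}.
\end{proof}

\section{Stably Bernoulli Markov fields are finitarily Bernoulli}\label{sec:cancel}

We now prove Theorem~\ref{thm:cancel}. Let $Y$ be a finite-valued i.i.d.\ process with the same entropy $\mathsf h>0$ as $X$. Both fields are Markov, both are mixing as factors of $V$, and $(X,V)\cong(Y,V)$. We use nothing else, so the roles of $X$ and $Y$ are symmetric.

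We repeatedly modify the isomorphism so that more and more of each field can be read from the other without $V$. The alternation between the two directions, the entropy gap and the marriage argument below are adapted from Keane and Smorodinsky~\cite{KS}. We also use the Rokhlin lemma and the Shannon--McMillan theorem for $\Z^2$~\cite{KW}.

A \textbf{block factor} is a finite-valued factor with bounded coding radius. For a finite-valued field $Z$, let $\ent(Z)$ be its entropy, and let
\[ \tp(Z):=\lim_{n\to\infty}n^{-2}\log\#\{n\times n\text{ patterns of $Z$ with positive probability}\}. \]
A block factor $\hat X$ of $X$ is \textbf{thin} if $\tp(\hat X)<\mathsf h$. A block factor \textbf{extends} $\hat X$ if it has $\hat X$ as one of its coordinates.

\begin{lemma}\label{lem:tower}
Let $M$ be a nonconstant block factor of $X$, let $L\ge1$ and $\ve>0$, and let $\mathcal A$ be an event for $X$. There is a family of disjoint $L\times L$ squares, whose set of lower left corners is a block factor of $M$, such that:
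\begin{enumerate}[(a)]
\item the origin is covered with probability at least $1-\ve$;
\item the probability that the origin lies in a square for which $\mathcal A$, translated to its corner, fails is at most $\P(\mathcal A^c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $M$ is mixing and nonconstant, so almost surely it has no period. The Rokhlin lemma gives a measurable family satisfying (a) with $\ve/2$. Approximate the event that $0$ is a corner by an event depending on finitely many values of $M$, and discard overlapping squares. This gives (a) for a block factor.

For $u\in[0,L)^2$, let $\mathcal B_u$ be the event that $u$ is a corner. These events are disjoint, so $L^2\P(\mathcal A^c\cap\mathcal B_u)\le\P(\mathcal A^c)$ for some $u$. Translating all squares by $-u$ gives (b).
\end{proof}

The corners of such a family are $L$-separated, so their indicator field has $\tp=O(L^{-2}\log L)$. In particular, $X$ has nonconstant block factors $M$ with $\tp(M)$ arbitrarily small.

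\begin{lemma}\label{lem:thin}
Let $\hat X$ be thin and let $\ve\in(0,1)$. Then $\hat X$ has a thin extension $\hat X'$ with a coordinate whose value at $0$ is either $X_0$ or a blank, the blank having probability at most $\ve$. In particular, $\ent(\hat X')$ can be made arbitrarily close to $\mathsf h$.
\end{lemma}

\begin{proof}
Fix $a$ with $\tp(\hat X)<a<\mathsf h$, and put $\eta=\ve(\mathsf h-a)/8$. Choose $n$, larger than the coding radius of $\hat X$, so that $\hat X$ has at most $e^{an^2}$ patterns on an $n\times n$ square. For large $L$, choose a subsquare $B$ of the $L\times L$ square that occupies a fraction between $1-\ve/2$ and $1-\ve/4$ of it. By the Shannon--McMillan theorem, some set of at most $e^{(\mathsf h+\eta)|B|}$ patterns of $X$ on $B$ has probability at least $1-\ve/4$. Apply Lemma~\ref{lem:tower} with $M=X$, with $\ve/4$, and with the event that $X|_B$ is in this set. In each square, reveal $X$ on the copy of $B$ if its pattern is in the set. Leave all other vertices blank, and adjoin this field to $\hat X$ to form $\hat X'$.

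We count the patterns of $\hat X'$ in a very large box. The positions of the revealed subsquares contribute $o(1)$ to the exponential rate as $L\to\infty$. Suppose that they cover a fraction $x$ of the box; asymptotically, $x\le1-\ve/4$. Their contents contribute at most $x(\mathsf h+\eta)$, and determine $\hat X$ on them except near their boundaries. The remaining vertices are covered by squares of a fixed $n\times n$ grid, occupying a fraction at most $1-x+O(n/L)$. So the rate is at most
\[ x(\mathsf h+\eta)+(1-x)a+o(1)\le\mathsf h-\eta+o(1), \]
and $\hat X'$ is thin for large $L$. The last claim holds because the conditional entropy of $X_0$ given $\hat X'_0$ is $O(\ve)$.
\end{proof}

An isomorphism $\Psi\colon(X,V)\cong(Y,V)$ defines a joint law of $X$ and $Y$. The next proposition changes it without creating new local patterns of two given thin factors.

\begin{prop}\label{prop:step}
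Let $\Psi\colon(X,V)\cong(Y,V)$, let $\hat X$ and $\hat Y$ be thin factors of $X$ and $Y$, and let $t\ge1$ and $\ve>0$. There are an isomorphism $\Psi'\colon(X,V)\cong(Y,V)$ and a thin extension $\hat X''$ of $\hat X$ such that:
\begin{enumerate}[(a)]
\item every $t\times t$ pattern of $(\hat X,\hat Y)$ with positive probability under $\Psi'$ has positive probability under $\Psi$;
\item under $\Psi'$, some block factor of $\hat X''$ almost surely takes at $0$ either the value $\hat Y_0$ or a blank, the blank having probability at most $3\ve$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:thin}, choose a thin extension $\hat X'$ of $\hat X$ and a number $b$ with
\[ \max\{\tp(\hat X),\tp(\hat Y)\}<b<\ent(\hat X'). \]
Choose a nonconstant block factor $M$ of $X$ with
\begin{equation}\label{eq:M}
b+\tp(M)<\ent(\hat X')\qquad\text{and}\qquad\tp(\hat X')+\tp(M)<\mathsf h.
\end{equation}
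Increase $t$, if necessary, beyond the coding radii of $\hat X'$ and $M$. We will take $n$ large, and then $L$ a large multiple of $n$.

\smallskip\noindent\textbf{Step 1: two partitions of a cell.}
Let $D$ be an $L\times L$ square, called a cell, divided into $n\times n$ tiles. Let $D^+=D+\Lambda_t$ and $D^{++}=D+\Lambda_{2t}$. The \emph{environment} of $D$ is
\[ e:=(M|_{D^+},\,X|_{D^{++}\setminus D}). \]
Changing $X$ in $D$ affects $M$ and $\hat X'$ only in $D^+$, where they are functions of $X|_{D^{++}}$. By the Markov property, the conditional law of $(X,V)|_D$, given all of $M$ and given $(X,V)$ outside $D$, depends only on $e$. Denote this probability space by $\Omega_e$.

Call a tile \emph{decided} if the observed values of $X|_D$ and of the first $L$ binary digits of each $V_v$, $v\in D$, almost surely determine $\hat Y$ on that tile under $\Psi$. Since $\Psi$ is continuous on a set of full measure, the expected fraction of undecided tiles tends to $0$ as $L\to\infty$ with $n$ fixed. Call a vertex $v$ \emph{free} if $v+\Lambda_t$ lies in one decided tile. Define two finite-valued functions on $\Omega_e$:
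\begin{itemize}
\item $P$ is the pattern of $\hat X'$ on $D^+$;
\item $Q$ lists the decided tiles, the values of $\hat Y$ on them, and the values of $\hat X$ at all non-free vertices of $D^+$.
\end{itemize}
Each tile contributes to $Q$ one bit, one pattern of either $\hat X$ or $\hat Y$, and $O(tn)$ further symbols. The set $D^+\setminus D$ contributes $O(tL)$ symbols. So $Q$ takes at most $e^{bL^2}$ values when $n$ and then $L$ are large.

\smallskip\noindent\textbf{Step 2: recoupling.}
Fix $e$, and view the support of $(P,Q)$ as a bipartite graph weighted by their joint law. If it contains a cycle, alternately add and subtract mass along the cycle until an edge disappears. Repeating this gives a coupling $\kappa_e$ with the same marginals whose support is a forest contained in the original support. Call a value of $P$ \emph{ambiguous} if it has at least two neighbors in this forest. A forest has fewer edges than vertices, so there are fewer ambiguous values than values of $Q$.

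There are at most $e^{(\tp(M)+o(1))L^2}$ environments. So at most $e^{(b+\tp(M)+o(1))L^2}$ patterns of $\hat X'$ on $D^+$ are ambiguous in some environment. By~\eqref{eq:M} and the Shannon--McMillan theorem, their total probability tends to $0$. Let $\mathcal A$ be the event that $P$ is unambiguous and its unique neighbor lists at least a fraction $1-\ve$ of the tiles as decided. Since the second marginal of $\kappa_e$ is the law of $Q$, we have $\P(\mathcal A)\to1$ as $L\to\infty$.

By interleaving digits and concatenating intervals, $\Omega_e$ is homeomorphic, up to null sets, to $[0,1]$ with Lebesgue measure. The level sets of $P$ and $Q$ become finite unions of intervals. An interval exchange therefore gives a measure-preserving homeomorphism $\Theta_e$ between full-measure subsets of $\Omega_e$ such that
\[ \big(P(\omega),Q(\Theta_e\omega)\big)\sim\kappa_e. \]

\smallskip\noindent\textbf{Step 3: the new isomorphism.}
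Apply Lemma~\ref{lem:tower} to $M$ and $\mathcal A$, with squares of side $L+4t$, and regard each square as the set $D^{++}$ of a cell. Condition on $M$ and on $(X,V)$ outside the cells. The conditional law of each cell given all the others depends only on its environment, so the cells are independent.

Let $\Theta$ act by $\Theta_e$ in every cell and as the identity elsewhere, using the same maps in translated cells. It preserves $M$, and hence the cells and their environments. So $\Theta$ is an isomorphism $(X,V)\cong(X,V)$, whose inverse acts by the maps $\Theta_e^{-1}$. Set $\Psi'=\Psi\circ\Theta$.

To prove (a), write $(X^\circ,V^\circ)=\Theta(X,V)$, and let $Y$ be the first coordinate of $\Psi(X^\circ,V^\circ)$. In each cell, let $p$ be the value of $P$ for $X$ and let $q$ be the value of $Q$ for $(X^\circ,V^\circ)$. The pair $(p,q)$ lies in the original support of $(P,Q)$. This has two consequences. First, $\hat X=\hat X^\circ$ except at the free vertices specified by the values $q$. Second, on each tile that $q$ lists as decided, the pattern of $(\hat X,\hat Y)$ is read from $(p,q)$, and so has positive probability under $\Psi$. A $t\times t$ square containing a free vertex lies in such a tile. On any other $t\times t$ square, $(\hat X,\hat Y)$ agrees with $(\hat X^\circ,\hat Y)$, which has the joint law given by $\Psi$. This proves (a).

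To prove (b), let $\hat X''$ consist of $\hat X'$, $M$, and the values of $X$ on the sets $D^{++}\setminus D$, with blanks elsewhere. Then $\tp(\hat X'')\le\tp(\hat X')+\tp(M)+O(t/L)$, which is less than $\mathsf h$ for large $L$ by~\eqref{eq:M}. From a bounded window of $\hat X''$ we can find the cell containing the origin, if any, together with its values of $e$ and $P$. If $P$ is unambiguous, then $q$ is its unique neighbor. If moreover $q$ lists the tile of the origin as decided, output the value of $\hat Y_0$ that it records. Otherwise output a blank. The probability of a blank is at most $\ve+\P(\mathcal A^c)+O(t/L)+\ve$, which is at most $3\ve$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
Start with any $\Psi_0\colon(X,V)\cong(Y,V)$ and with constant factors $\hat X$ and $\hat Y$, which are thin because $\mathsf h>0$.

At an odd stage $k$, first use Lemma~\ref{lem:thin} to extend $\hat Y$ so that it reveals $Y_0$ with high probability. Then apply Proposition~\ref{prop:step} to $\Psi_{k-1}$, and replace $\hat X$ by $\hat X''$. We obtain an isomorphism $\Psi_k$ and a local function $f_k$ of $\hat X$, hence of $X$. Under $\Psi_k$, the value $f_k(X)$ is either a blank or the value $Y_0$ as revealed by $\hat Y_0$, and the blank has probability at most $1/k$. At an even stage do the same with $X$ and $Y$ exchanged, obtaining a local function $g_k(Y)$ that is either a blank or $X_0$.

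Each of these rules says that certain finite patterns of $(\hat X,\hat Y)$ have probability zero. The factors are only ever extended. At every stage we choose $t$ larger than the patterns in all earlier rules, so that Proposition~\ref{prop:step}(a) preserves those rules.

Let $\lambda$ be a subsequential weak limit of the joint laws of $(X,Y)$ under $\Psi_k$. It is translation-invariant, has the correct marginals, and obeys every rule, since the rules concern cylinder sets. Almost surely under $\lambda$, some $f_k(X)$ is not blank and then equals $Y_0$, and some $g_k(Y)$ is not blank and then equals $X_0$. Thus each of $X$ and $Y$ is a finitary equivariant function of the other, and the two functions are mutually inverse.
\end{proof}

\end{document}
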